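\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\ZZ{{\bf Z}}
\def\CC{{\bf C}}
\def\QQ{{\bf Q}}
\def\FF{{\bf F}}
\def\PP{{\bf P}}
\def\Sp{{\rm Sp}}
\def\Tr{{\rm Tr}}
\def\St{{\rm St}}
\def\ord{{\rm ord}}
\def\cO{{\cal O}}
\def\cZ{{\cal Z}}
\def\cY{{\cal Y}}
\def\mm{{\mathfrak m}}

\newtheorem{prop}{\rm PROPOSITION}[section]
\newtheorem{dfn}[prop]{\rm DEFINITION}
\newtheorem{rem}[prop]{\rm REMARK}
\newtheorem{lem}[prop]{\rm LEMMA}

\title{A FINITENESS THEOREM FOR SUBFIELDS OF SIEGEL MODULAR FUNCTION FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $H$ have index $d$ in $\Sp(2g,\ZZ)$, $g\geq 2$. We prove that every
subfield of index at most $d/(C\log^C 2d)$ in the function field of
${\cal H}/H$ is of general type, where $C$ depends only on $g$. The bound is
optimal up to the logarithmic factor, and for prime power level this factor
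is replaced by a constant.
\end{abstract}

\section{Introduction}

Fix $g\geq 2$ and let ${\cal H}$ be the space of complex symmetric $g\times g$
matrices with positive definite imaginary part. It has dimension
$n=g(g+1)/2$, and the symplectic group acts on it by fractional linear
transformations. If $H\subset\Sp(2g,\QQ)$ is commensurable with
$\Gamma=\Sp(2g,\ZZ)$, then ${\cal H}/H$ is a moduli space of polarized abelian
varieties with level structure. We measure its size by the {\it covolume}
$$d=|\Gamma:\Gamma\cap H|\,/\,|H:\Gamma\cap H|,$$
which is the index of $H$ when $H\subseteq\Gamma$. We call a prime $p\geq 5$
{\it good}\/ if the adelic closure of $H$ contains a hyperspecial subgroup of
$\Sp(2g,\QQ_p)$. For $H\supseteq\Gamma(N)$, every $p\geq5$ prime to $N$ is good.

Borisov \cite{Borisov} proved that for $g=2$ only finitely many subgroups
$H\subseteq\Gamma$ of finite index give a quotient that is not of general type.
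We show that general type is inherited by all subfields of the function field,
up to an index almost as large as $d$; see Proposition \ref{main}. Subfields
are understood to contain $\CC$, and the index is the degree of the extension.

\medskip
{\bf Finiteness Theorem.} There is a constant $C$, depending only on $g$, such
that a subfield of index $\delta$ in $\CC({\cal H}/H)$ is of general type in
each of the following cases:

(1) $\delta\leq d/p^C$ for some good prime $p$;

(2) $\delta\leq d/(C\log^C 2d)$.

\noindent
In particular, for every $\delta$ there are only finitely many subgroups
$H\subseteq\Gamma$ of finite index such that ${\cal H}/H$ has a dominant
rational map of degree at most $\delta$ to a variety that is not of general type.
\medskip

The case $g=2$, $\delta=1$ is Borisov's theorem. The field $\CC({\cal H}/H)$
always has a purely transcendental subfield of index at most $Cd$, so the
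exponent of $d$ cannot be improved. It follows that the degree of
irrationality of ${\cal H}/H$, that is, the least degree of a dominant rational
map to $\PP^n$, is $d^{1+o(1)}$. It has exact order $d$ whenever there is a good
prime of bounded size, for instance at prime power level. Thus it has order
$\ell^{10}$ for abelian surfaces with full level $\ell$, and order $\ell^2$ for
abelian surfaces with a polarization of type $(1,\ell)$, where $\ell$ is prime.
We have not been able to remove the logarithm for levels divisible by all
small primes, and we do not compute $C$.

The model for this statement is the case $g=1$. There Thompson's finiteness
theorem \cite{Thompson} is sharpened, for congruence subgroups of the modular
group, by Abramovich's linear lower bound on the gonality \cite{Abramovich}.
In higher dimension, finiteness theorems for general type were obtained for
orthogonal groups by Ma \cite{Ma}, and for certain unitary groups by Horinaga,
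Maeda and Yamauchi \cite{HMY}. The closest lower bound on irrationality that we
know is due to Brunebarbe \cite{Brunebarbe}: every curve in ${\cal H}/\Gamma(N)$
has gonality at least $N/6g$. Here $d$ has order $N^{g(2g+1)}$. Our theorem
concerns rational maps and makes no claim about all curves. Polynomial upper
bounds for moduli of polarized abelian surfaces are given in \cite{ABL}.

The proof goes by reduction modulo a good prime. As in \cite{BDELU}, we want
enough canonical forms to separate a general fibre of a rational map. In
characteristic $p$ there is a combination $\Theta$ of two isogeny
correspondences whose branches cancel along the Hasse divisor $D$. It plays
the role of the fact, used by Ogg \cite{Ogg}, that supersingular points are
fixed by the square of Frobenius. Applying $\Theta$ to a family of subvarieties
increases the determinant of the normal bundle by $D$. This forces the
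translated subvarieties into larger ones of comparable degree. After at most
$n$ steps we reach the whole variety, whose degree is proportional to $d$.

Section 2 contains what we need about the moduli space in characteristic $p$.
Section 3 adapts the differentiation method of \cite{EKL} to base loci, with a
multiplicity bound in the spirit of \cite{Helmke}. The main construction is in
Section 4, and Section 5 deduces the theorem in characteristic $p$. Section 6
returns to $\CC$. It uses a general lifting statement, which is proved in
Section 7 from Bhatt's vanishing theorem.

\section{The Hasse divisor and isogenies on Satake and toroidal
compactifications}

The letter $C$ denotes positive constants that depend only on $g$; they may
change from line to line. We fix a good prime $p$ and put
$k=\overline{\FF}_p$. By \cite{BMS}, $H$ is a congruence group. After rescaling
the symplectic form, $H$ preserves an integral lattice $\Xi$ that is self-dual
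at $p$. In Sections 2--5 we assume that $H$ acts trivially on $\Xi/3\Xi$ and on
$\Xi^\vee/3\Xi^\vee$.

Identify $\CC$ with the algebraic closure of the fraction field of the ring
$W(k)$ of Witt vectors. Then ${\cal H}/H$ has a smooth model over $W(k)$. It is
a component of a fine moduli scheme of abelian varieties with prime-to-$p$
polarization and level structure. It has a smooth projective toroidal
compactification $\overline{\cal X}$ with connected fibres \cite{FC,Lan}.

Let $X\subset\overline X$ be the special fibres, and let $X^*$ be the normal
Satake compactification of $X$. The boundary of $X^*$ has codimension
$g\geq 2$. Let $\lambda$ be the determinant of the Hodge bundle, so that
$\omega_X=\lambda^{g+1}$.

\begin{prop}\label{L}
There is an integer $w$, depending only on $g$, such that $L=\lambda^w$
descends to an ample line bundle on $X^*$ and has sections $y_0,\dots,y_n$ that
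define a finite, generically \'etale morphism $X^*\to\PP^n$. The number $V=L^n$
satisfies $d/C\leq V\leq Cd$.
\end{prop}

{\em Proof.} Zarhin's construction $A\mapsto(A\times A^\vee)^4$, see
\cite[IX.1]{MB}, maps $X$ to the moduli scheme of principally polarized abelian
varieties of dimension $8g$ with level $3$ structure. This map is unramified by
the Kodaira--Spencer isomorphism. It extends to the Satake compactifications,
and the Hodge line bundle pulls back to $\lambda^8$, see \cite[V.2]{FC}. A fixed
power of the Hodge line bundle is very ample on the target over $\ZZ[1/3]$.
Pull back $n+1$ general sections of that power. Finally, $V$ can be computed
in characteristic zero, where it is proportional to $d$. \hfill$\Box$

\medskip
Let $D\subset\overline X$ be the divisor of the Hasse invariant $h$. Thus
$\cO(D)=\lambda^{p-1}$.

\begin{prop}\label{hasse}
The divisor $D$ is reduced, and its generic points lie in $X$. A local section
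of $\omega_{\overline X}(D)$ has no pole along any divisorial valuation centred
in its domain of definition, except possibly along the components of $D$.
\end{prop}

{\em Proof.} The Hodge bundle and the conjugate bundle are Lagrangian in
$H^1_{\rm dR}$. Up to a unit, $h$ is the determinant of the pairing between
them. Suppose they meet in dimension $r$ at $x\in X$. Write one as the graph of
a symmetric matrix over the other, and split off the part that is invertible at
$x$. Then $h$ is a unit times $\det Q$, where $Q$ is a symmetric $r\times r$
matrix that vanishes at $x$.

The conjugate bundle is horizontal. Hence $dQ(x)$ is the Kodaira--Spencer form
restricted to the intersection, and the entries $Q_{ij}$, $i\leq j$, are part of
a system of coordinates. At a boundary point, the completed local ring is a
power series ring over the deformation ring of the abelian part, and $h$ is a
unit times the Hasse invariant of that part. So $D$ contains no boundary
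divisor, and the same description of $h$ holds \'etale locally on all of
$\overline X$.

Blow up successively the loci where $Q$ has corank $j=r,\dots,2$, as in the
construction of complete quadrics. The total space and the strict transform of
$D$ are smooth. Along the $j$-th exceptional divisor a generator of
$\omega(D)$ has order $j(j+1)/2-1-j\geq 0$. We are left with a form that has at
most a simple pole along a smooth divisor. Such a form has no pole along any
further exceptional divisor. \hfill$\Box$

\medskip
Let $A$ be an ordinary geometric point of $X$ and put
$\Lambda={\rm Hom}(\mu_{p^\infty},A[p^\infty])\simeq\ZZ_p^g$. The group
$A[p^\infty]$ is the product of $\Lambda\otimes\mu_{p^\infty}$ and its dual.
Therefore every lattice $\Lambda'\subset\Lambda\otimes\QQ$ determines a
$p$-power quasi-isogeny $A\to A_{\Lambda'}$ that preserves the polarizations
exactly. It transports the level structure without changing its multiplier, so
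$A_{\Lambda'}$ is again a point of $X$. Let $\Omega$ be a separable closure of
$k(X)$. We use three standard facts.

\medskip
(a) The completion of $X$ at a closed ordinary point is a formal torus whose
cocharacter lattice is the lattice $S(\Lambda)$ of symmetric tensors in
$\Lambda\otimes\Lambda$. For $\Lambda'\supseteq\Lambda$ the map
$A\mapsto A_{\Lambda'}$ is the isogeny of formal tori given by
$S(\Lambda)\subseteq S(\Lambda')$, see \cite{Katz}. Consequently, if $A$ is the
generic point of $X$, then $A_{\Lambda'}$ belongs to $X(\Omega)$ and again lies
over the generic point.

(b) We have $A_{p^{-1}\Lambda}=A^{(p^2)}$. This defines a $k$-morphism
$\Phi:X^*\to X^*$ with $\Phi^*k(X)=k(X)^{p^2}$ and $\Phi^*L=L^{p^2}$.

(c) For the generic point $A$, the image of ${\rm Gal}(\Omega/k(X))$ in
${\rm GL}(\Lambda)$ is open, see \cite[V.7]{FC}.
\medskip

From now on $A$ denotes the generic point of $X$.

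\begin{prop}\label{degW}
Let $\Lambda\subseteq\Lambda'\subseteq p^{-1}\Lambda$, and let
$W\subset\overline X\times\overline X$ be the closure of $(A,A_{\Lambda'})$.
Both projections of $W$ have degree at most $p^C$. If $L_1,L_2$ are the two
pullbacks of $L$, then $p^CL_1-L_2$ and $p^CL_2-L_1$ are big on $W$.
\end{prop}

{\em Proof.} In characteristic zero let $T$ be the Hecke correspondence of the
polarization preserving quasi-isogenies $\alpha$ such that $p\alpha$ is an
isogeny. Its degree is at most the number of subgroups of $(\ZZ/p^2\ZZ)^{2g}$,
and $L_1,L_2$ are numerically equivalent on it. By the theory of canonical
lifts, $W$ lies in the special fibre of the closure of $T$. The $L_i$ are nef,
so
$$(L_1+L_2)^n\cdot W\leq(L_1+L_2)^n\cdot T\leq p^CV.$$
The number $L_i^n\cdot W$ is $V$ times the degree of the $i$-th projection.
This gives the first claim. The second follows from Siu's criterion
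\cite[2.2.15]{Lazarsfeld}: a difference $M_1-M_2$ of nef divisors is big if
$M_1^n>nM_1^{n-1}M_2$. \hfill$\Box$

\begin{dfn}\label{theta}
We define the zero-cycle
$$\Theta(A)=[A_{p^{-1}\Lambda}]-\sum_{\Lambda'}[A_{\Lambda'}],$$
where $\Lambda'$ runs over the sublattices of index $p$ in $p^{-1}\Lambda$.
\end{dfn}

\begin{prop}\label{cancel}
Extend the valuation of a component of $D$ to $\overline\Omega$. The reduction
of every point in Definition \ref{theta} lies over a generic point of $D$, and
the reduction of the cycle $\Theta(A)$ is divisible by $p$.
\end{prop}

{\em Proof.} The reduction $\bar A$ has $p$-rank $g-1$, see \cite{NO}. The
multiplicative part of its $p$-divisible group lifts to a $p$-divisible
subgroup. It therefore defines a saturated sublattice
$\Lambda_0\subset\Lambda$ of rank $g-1$. The corresponding lattice for the
reduction of $A_{\Lambda'}$ is $\Lambda'\cap\QQ\Lambda_0$.

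This lattice determines the reduction of $A_{\Lambda'}$. Indeed, suppose that
the quasi-isogeny between two such reductions is an isomorphism on the
multiplicative parts. By duality it is an isomorphism on the \'etale parts. On
the remaining parts it is a quasi-isogeny of height zero between
one-dimensional formal groups, hence an isomorphism as well. In the same way
$\bar A$ is recovered from the reduction of $A_{\Lambda'}$ and a lattice. So
both have fields of definition of transcendence degree $n-1$, which proves the
first claim.

The lattices in the sum correspond to hyperplanes in $p^{-1}\Lambda/\Lambda$.
The hyperplane $P_0=p^{-1}\Lambda_0/\Lambda_0$ gives the same reduction as
$p^{-1}\Lambda$, so these two terms cancel. The other hyperplanes fall into
groups of $p$ according to their intersection with $P_0$. \hfill$\Box$

\section{Upper bounds on the degrees of base loci}

In this section $B$ is a variety over $k$ and $K=k(B)$. We put
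$$R_m=K\otimes H^0(X^*,L^m)=K\otimes H^0(X,L^m).$$
Degrees of subvarieties of $X^*_K$ are taken over $K$ with respect to $L$.

\begin{dfn}
An integral closed subscheme $Y\subseteq X^*_K$ is called {\em moving} if its
closure $\cY\subseteq B\times X^*$ dominates $X^*$. The local ring of $X^*_K$ at
its generic point is then regular, and $\ord_Y$ denotes the order with respect
to the maximal ideal.
\end{dfn}

\begin{lem}\label{diff}
There are a constant $e\leq C$ and additive operators $P_I$ on
$\bigoplus R_m$, indexed by multi-indices, with the following properties for
every moving $Y$ of codimension $c\geq1$.

(1) $P_IR_m\subseteq R_{m'}$ for some $m'$ with $m\leq m'\leq m+2e|I|$.

(2) $\ord_YP_Is\geq\ord_Ys-|I|$, and $\ord_Ys$ is the least $|I|$ for which
$P_Is$ does not vanish on $Y$.

(3) For fixed $t>0$ and large $m$, the condition $\ord_Ys\geq tm$ defines a
subspace of $R_m$ of codimension at most $C(1+t)^nt^cm^n\deg Y$.
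\end{lem}

{\em Proof.} Regard sections as homogeneous functions on the smooth variety
$\widetilde X=X\times_{\PP^n}({\bf A}^{n+1}-0)$. The Jacobian $J$ of
$y=(y_0,\dots,y_n)$ is a section of $\lambda^{g+1}\otimes L^{n+1}$, so
$\Delta=J^w$ lies in $R_e$ with $e=g+1+w(n+1)$. Together with a separating
transcendence basis of $K$, the $y_i$ are \'etale coordinates on an open subset
of $B\times\widetilde X$. Let $\partial^{[I]}$ be the Hasse derivatives in these
coordinates, and put $P_I=\Delta^{2|I|}\partial^{[I]}$.

In local coordinates $x$ on $\widetilde X$, the equation
$y(x+\xi)=y(x)+J^2\varepsilon$ has a solution $\xi$ that is a power series in
$\varepsilon$ with regular coefficients. To see this, substitute $\xi=J\xi'$,
multiply by the adjugate of the Jacobian matrix and divide by $J^2$. Hence
$P_Is$ is regular, and (1) follows by counting degrees.

Our coordinates are \'etale at a general closed point of the cone over $\cY$.
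Since $k$ is perfect, the cone is smooth there, and $\ord_Y$ is the order at
such a point. This gives (2).

For (3), choose $c$ of the coordinate directions that span the normal space of
the cone. Let $I$ run over the multi-indices with $|I|=j$ in these directions.
On sections of order at least $j$ the maps $s\mapsto P_Is|_Y$ are $K$-linear,
and their common kernel consists of the sections of order greater than $j$. For
$j<tm$ we get at most $C(tm)^c$ maps in all. For large $m$ each of them has
rank at most $C(m+2etm)^{n-c}\deg Y$. \hfill$\Box$

\begin{dfn}
Let $Z$ be a nonempty finite union of moving subvarieties of codimension
$c\geq1$. Let $R_m(t)\subseteq R_m$ consist of the sections of order at least
$tm$ along every component of $Z$. Let ${\rm Bs}(t)$ be the set of common zeros
of all $R_m(t)$, $m\geq1$. We denote by $\tau(Z)$ the supremum of those $t>0$
for which every component of $Z$ is a component of ${\rm Bs}(t)$.
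\end{dfn}

The sets ${\rm Bs}(t)$ increase with $t$ and equal $Z$ for small $t$, so
$\tau(Z)>0$. Each of them is cut out by a single $R_m(t)$ with $m$ sufficiently
divisible. We put $\tau_0=w(n+1)$.

\begin{prop}\label{grow}
If $\tau(Z)\leq\tau_0$, then some component $Z_0$ of $Z$ is strictly contained
in a moving subvariety $Y$ such that
$$\deg Y\leq C\deg Z,\qquad {\rm mult}_{Z_0}Y\leq C\deg Z/\deg Z_0.$$
\end{prop}

{\em Proof.} Write $\tau=\tau(Z)$. Some component $Z_0$ lies strictly inside a
component $Y_1$ of ${\rm Bs}(2\tau)$. Choose components $Y_i$ of
${\rm Bs}(2^i\tau)$ with $Y_1\subseteq\dots\subseteq Y_{n+1}$. Two consecutive
ones coincide. We obtain a moving $Y\supset Z_0$ of codimension $c'<c$ that is a
component of both ${\rm Bs}(t/2)$ and ${\rm Bs}(t)$, where
$\tau\leq t\leq2^{n+1}\tau$.

We first prove that
\begin{equation}\label{degY}
\deg Y\leq C\tau^{c-c'}\deg Z.
\end{equation}
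By Lemma \ref{diff}(3), $R_m(t)$ has codimension at most $Ct^cm^n\deg Z$ for
large $m$. If $c'=0$, then $R_m(t)=0$, and (\ref{degY}) follows. So let $c'>0$.

Put $\epsilon=(2+2^{n+2}e\tau_0)^{-1}$. If $s\in R_m(t)$ and
$|I|\leq\epsilon tm$, then $P_Is\in R_{m'}(t/2)$ by Lemma \ref{diff}, so $P_Is$
vanishes on $Y$. Therefore
$$\ord_Ys\geq\epsilon tm\quad\mbox{for all $m$ and all }s\in R_m(t).$$

Let $(\cO,\mm)$ be the local ring of $X^*_K$ at $Y$, and let $r=\dim Y$. Choose
a system of parameters $s_1,\dots,s_{c'}\in R_{m_0}(t)$ of $\cO$. Choose
$l_0,\dots,l_r\in R_1$ with no common zero on $Y$, and trivialize $L$ by $l_0$.
The ring $\cO$ contains the field $F=K(l_1/l_0,\dots,l_r/l_0)$, and
$|K(Y):F|=\deg Y$. Fix finitely many sections $v$ that span
$\cO/(s_1,\dots,s_{c'})$ over $F$.

Let $N$ be large, $m=3Nm_0$ and $j=\lfloor\epsilon tm_0N\rfloor$. Then
$(s_1,\dots,s_{c'})^N\subseteq\mm^j$. So $\cO/\mm^j$ is spanned over $F$ by the
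sections $s^Iv$ with $|I|<N$, which have degree at most $2Nm_0$. Select an
$F$-basis among them, and multiply it by all monomials in the $l_i/l_0$ of
degree at most $Nm_0$. This shows that the $K$-linear map $R_m\to\cO/\mm^j$ has
rank at least
$$\binom{j+c'-1}{c'}\binom{Nm_0+r}{r}\deg Y\ \geq\ C^{-1}t^{c'}m^n\deg Y.$$
The kernel contains $R_m(t)$, which proves (\ref{degY}).

Finally, $Z_0$ is a component of ${\rm Bs}(\tau/2)$. So for a suitable $m$ there
are $c-c'$ sections in $R_m(\tau/2)$ that form a system of parameters of the
local ring of $Y$ at $Z_0$. B\'ezout's inequality gives
$$(\tau m/2)^{c-c'}\,{\rm mult}_{Z_0}Y\cdot\deg Z_0\leq m^{c-c'}\deg Y.$$
Both claims now follow from (\ref{degY}). \hfill$\Box$

\section{Translates of separable families}

\begin{dfn}
A {\em separable family of codimension $c$} consists of a projective variety
$B$ of dimension $c$ and an integral subvariety
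$\cZ\subseteq B\times\overline X$ that dominates $B$ and is generically \'etale
over $\overline X$. Its generic fibre $Z$ over $K=k(B)$ defines a moving
subvariety of codimension $c$. We put $\deg\cZ=\deg Z$.
\end{dfn}

The projection to $B$ is allowed to be inseparable. We denote the projection
to $\overline X$ by $\phi$, and we use the same letter for a moving subvariety
of $X_K^*$ and for its strict transform in $\overline X_K$. In this section
$c\geq1$.

If $x\in X(\Omega)$ lies over the generic point, the fibre $\cZ(x)$ is a finite
subset of $B(\Omega)$. By fact (a) we can form the Galois invariant zero-cycle
$$\cZ(\Theta(A))=\cZ(A_{p^{-1}\Lambda})-\sum_{\Lambda'}\cZ(A_{\Lambda'}).$$
Each Galois orbit in its support is of the form $\cZ_i(A)$ for a separable
family $\cZ_i$ with base $B$. We reduce the coefficients modulo $p$ and write
the result as
$$\Theta\cZ=\sum_in_i\cZ_i,\qquad n_i\in\FF_p^*.$$
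Let $\cZ'=\bigcup\cZ_i$, with the reduced structure, and let $Z'$ be its generic
fibre over $B$.

\begin{prop}\label{nonzero}
$\Theta\cZ\neq0$.
\end{prop}

{\em Proof.} Otherwise $\cZ(A_{p^{-1}\Lambda})$ meets $\cZ(A_{\Lambda'})$ for
some $\Lambda'$ of index $p$ in $p^{-1}\Lambda$. So one geometric generic point
$(b,x)$ of $\cZ$ has the following property: there is an overlattice of index
$p$ of the lattice of $x$ such that the corresponding point $x'$ satisfies
$(b,x')\in\cZ$. Since $\cZ$ is irreducible, all its geometric generic points
have this property, and $(b,x')$ is one of them. Starting from $b\in\cZ(A)$ we
get a strictly increasing chain
$\Lambda\subset\Lambda_1\subset\Lambda_2\subset\cdots$ with
$b\in\cZ(A_{\Lambda_j})$ for all $j$.

For $\Lambda'\supseteq\Lambda$ let $\Omega(\Lambda')\subseteq\Omega$ be the
separable closure of the field of definition of $A_{\Lambda'}$. By (a), these
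fields decrease as $\Lambda'$ increases. Let $u\in\Omega$ be a coordinate of $b$
that is not in $k$. As $\phi$ is generically \'etale, $u\in\Omega(\Lambda_j)$
for all $j$. The union of the $\Lambda_j$ contains a line $\QQ_pv$, where we may
take $v\in\Lambda$. Thus
$$u\in\Omega(\Lambda+p^{-j}\ZZ_pv)\quad\mbox{for all }j.$$
The stabilizer of $u$ in the Galois group is open. By (c), the same is
therefore true for $g$ linearly independent vectors $v_1,\dots,v_g$ in place of
$v$. There is a $j_0$ such that for all $j$
$$\sum_iS(\Lambda+p^{-j}\ZZ_pv_i)\supseteq p^{j_0-j}S(\Lambda),$$
because the left side contains $p^{-j}(v_i\otimes a+a\otimes v_i)$ for all
$a\in\Lambda$.

Fix $j>j_0$. Expand $u$ at a general closed point of an \'etale $X$-scheme on
which $u$ and the $g$ corresponding maps to $X$ are defined. By (a), the
expansion is invariant under the kernels of $g$ isogenies of the formal torus.
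These kernels generate a group scheme that contains the $p^{j-j_0}$-torsion. So
$u$ is a $p^{j-j_0}$-th power in the completion, and hence in the finitely
generated field $k(X)(u)$. This holds for all $j$, so $u\in k$, a contradiction.
\hfill$\Box$

\medskip
We view the dualizing sheaf $\omega_{\cZ'}$ as a sheaf of rational $n$-forms on
the components of $\cZ'$.

\begin{prop}\label{section}
For every local section $\eta$ of $\omega_{\overline X}(D)$, the forms
$n_i\phi^*\eta$ on the $\cZ_i$ define a local section of $\omega_{\cZ'}$.
Consequently the sheaf ${\cal E}xt^c(\cO_{Z'},\cO(-D))$ on $\overline X_K$ has a
nonzero global section.
\end{prop}

{\em Proof.} The dualizing sheaf satisfies $S_2$, so it is enough to check this
at a point $z\in\cZ'$ of codimension one. Suppose first that $\phi(z)$ is not a
generic point of $D$. The points of the normalization over $z$ induce divisorial
valuations of $k(X)$, along which $\eta$ is regular by Proposition \ref{hasse}.
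So $\phi^*\eta$ is regular on the normalization, and such forms belong to
$\omega_{\cZ'}$.

Now let $\phi(z)$ be a generic point of $D$, with local ring $R$. Over $R$ the
scheme $\cZ'$ is finite and flat, and
$\omega_{\cZ'}={\rm Hom}_R(\cO_{\cZ'},\omega_X)$. Our form corresponds to the map
$$u\mapsto\sum_in_i{\rm tr}_{\cZ_i/X}(u)\cdot\eta,\qquad u\in\cO_{\cZ'}\otimes R.$$
Since $\eta$ has at most a simple pole, we must show that the sum lies in the
maximal ideal of $R$. Its residue is the value of $u$ on the reduction of the
zero-cycle $\sum n_i\cZ_i(A)$.

The family $\cZ$ is also finite and flat over the generic points of $D$. By the
first claim of Proposition \ref{cancel}, the reduction of $\cZ(A_{\Lambda'})$
therefore depends only on the reduction of $A_{\Lambda'}$. By the second claim,
the reduction of $\cZ(\Theta(A))$ is zero modulo $p$, as required.

We have constructed a section of
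$\omega_{\cZ'}\otimes\omega_{\overline X}^{-1}(-D)$. It is nonzero by Proposition
\ref{nonzero} and the separability of $\phi$. Over the generic point of $B$
this sheaf is isomorphic to ${\cal E}xt^c(\cO_{Z'},\cO(-D))$. \hfill$\Box$

\medskip
The second part of the next statement is a version of a result of
Musta\c t\u a and Schwede \cite{MS}.

\begin{prop}\label{frob}
Let $Z$ be a finite union of moving subvarieties of codimension $c$, with
$\tau(Z)>\tau_0$.

(1) If $c<n$, then ${\cal E}xt^c(\cO_Z,\cO(-D))$ has no nonzero section on
$\overline X_K$.

(2) If $c=n$, then $H^0(\overline X_K,\omega(D))$ maps onto
$\omega(D)\otimes\cO/I_Z^2$.
\end{prop}

{\em Proof.} Let ${\cal M}={\cal H}^c_Z(\cO)$ be the local cohomology sheaf. As
$\overline X_K$ is regular, ${\cal M}$ embeds into the sum of its stalks at the
generic points of $Z$. For an ideal $J$ with zero set $Z$, the subsheaf of
${\cal M}$ killed by $J$ is the coherent sheaf ${\cal E}xt^c(\cO/J,\cO)$.

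If the proposition fails, there is a nonzero section $\beta$ of
${\cal M}\otimes\lambda^{1-p}$ that is killed by $I_Z^2$. In case (2) it is
provided by Serre duality, and it maps to zero in
$H^n(\overline X_K,\lambda^{1-p})$. Let $q$ be a power of $p$. The Frobenius image
$\beta^q$ is a section of ${\cal M}\otimes\lambda^{(1-p)q}$. It is nonzero,
because Frobenius is injective on the top local cohomology of a regular local
ring. At each generic point of $Z$ it is killed by
$(\mm^2)^{[q]}\supseteq\mm^{(n+1)q}$.

Fix $t$ with $\tau_0<t<\tau(Z)$, and fix $m$ such that $R_m(t)$ cuts out
${\rm Bs}(t)$. Let $J$ be the intersection of the primary components, along the
components of $Z$, of the base ideal of $R_m(t)$. Multiply $\beta^q$ by as many
elements of $R_m(t)$ as possible without getting zero. If there are $N$ factors,
then $Ntm<(n+1)q$, and the product is killed by $J$. We obtain a nonzero section
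of
$${\cal E}xt^c(\cO/J,\cO)\otimes\lambda^{-M},\qquad M=(p-1)q-wmN\geq q.$$

The ideal $J$ does not depend on $q$. In case (1), push the sheaf forward to
$X_K^*$. All its associated subvarieties have positive dimension and $L$ is
ample, so it has no sections for large $M$. In case (2), the section still maps
to zero in $H^n(\overline X_K,\lambda^{-M})$. By duality the global sections of
$\omega\otimes\lambda^M$ do not map onto $\omega\otimes\lambda^M\otimes\cO/J$.
This is impossible for large $M$, because $J$ defines a fixed finite subscheme of
$X_K$. \hfill$\Box$

\section{Finiteness Theorem in characteristic $p$}

We keep the notation $Z'$ of Section 4.

\begin{prop}\label{step}
Let $\cZ$ be a separable family of codimension $c\geq1$ with
$\tau(Z')\leq\tau_0$. Then there is a separable family of smaller codimension
whose degree is at most $p^C\deg\cZ$.
\end{prop}

{\em Proof.} Each $\cZ_i$ is the image of a component of $\cZ\times_{\overline X}W$
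that dominates one of the correspondences $W$ of Proposition \ref{degW}. There
are at most $p^C$ such components. The generic fibre of this component over $B$
projects onto $Z_i$ and onto $Z$ with degrees at most $p^C$. On it, both
$p^CL_1-L_2$ and $p^CL_2-L_1$ are $\QQ$-effective. Since $L_1$ and $L_2$ are nef,
we get
$$p^{-C}\deg Z\leq\deg Z_i\leq\deg Z'\leq p^C\deg Z.$$
Proposition \ref{grow} now gives a moving $Y$ of codimension $c'<c$ and a
component $Z_i\subset Y$, with $\deg Y\leq p^C\deg Z$ and
${\rm mult}_{Z_i}Y\leq p^C$.

The projection $\cY\to X^*$ need not be separable. Let $\mu$ be the generic
length of the components of its geometric generic fibre. The family $\cZ_i$
defines a closed point of the generic fibre, with separable residue field and
multiplicity ${\rm mult}_{Z_i}Y$. The multiplicity at such a point is unchanged
by passing to the algebraic closure. Hence $\mu\leq p^C$.

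Consider the local Artin rings $k(\cY)\otimes_{k(X)}k(X)^{1/p^a}$, which have
length at most $\mu$. As long as the residue field is inseparable over
$k(X)^{1/p^a}$, increasing $a$ by one multiplies the length by at least $p$, by
MacLane's criterion. So the residue field is separable for some $a$ with
$p^a\leq\mu$, and also for all larger $a$. By fact (b), the reduced preimage
$\cY'$ of $\cY$ under $1\times\Phi^a$ is separable over $X$. Its generic fibre
over $B$ has degree at most $p^{2an}\deg Y\leq p^C\deg Z$.

It remains to cut down the base. Take a general closed point $(b,x)\in\cY'$.
Then $\cY'\to X$ is smooth at this point, and $\cY'$ is flat over a smooth
neighbourhood of $b$. The relative tangent space over $X$ is a subspace of
$T_bB$ of dimension $c-c'$. Choose a subvariety $B'\subset B$ of dimension $c'$
that is smooth at $b$ and transversal to this subspace. The component of
$\cY'|_{B'}$ through $(b,x)$ is \'etale over $X$ at that point. By flatness it
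dominates $B'$, and its generic fibre has degree at most $p^C\deg Z$.
\hfill$\Box$

\begin{prop}\label{families}
Every separable family of codimension $c<n$ has degree at least $V/p^C$.
\end{prop}

{\em Proof.} For $c=0$ the degree is $V$. For $0<c<n$, Propositions
\ref{section} and \ref{frob}(1) show that $\tau(Z')\leq\tau_0$. So we can apply
Proposition \ref{step} and use induction on $c$. \hfill$\Box$

\medskip
For a finite extension of function fields over $k$, separable or not, $\Tr$
denotes the trace of duality theory on top differential forms. It is surjective
and transitive, and for separable extensions it is the usual trace.

\begin{prop}\label{charp}
{\bf Finiteness Theorem in characteristic $p$.} Let
$k\subset K\subseteq k(X)$ be a subfield of index at most $V/p^C$. Then there are
regular $n$-forms $\omega_0,\dots,\omega_n$ on $\overline X$ whose traces to $K$
have algebraically independent ratios $\Tr\,\omega_i/\Tr\,\omega_0$,
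$1\leq i\leq n$.
\end{prop}

{\em Proof.} Let $B$ be a projective model of $K$, and let $\cZ$ be the graph of
the rational map $f$ from $\overline X$ to $B$. It is a separable family of
codimension $n$ and degree $|k(X):K|$. If $C$ is large enough, Propositions
\ref{step} and \ref{families} force $\tau(Z')>\tau_0$.

For $\eta\in H^0(\overline X,\omega(D))$ put
$$T_{\cZ}(\eta)=\sum_in_i\Tr_{\cZ_i/B}(\phi^*\eta).$$
Define $T_0(\eta)$ in the same way from the diagonal of
$\overline X\times\overline X$, viewed as a separable family with base
$\overline X$. By Proposition \ref{section}, $T_0(\eta)$ is the trace of a global
section of a dualizing sheaf under a proper map. So it is a regular form on
$\overline X$. The cycle $\cZ(\Theta(A))$ is the image of $\Theta(A)$ under $f$.
Hence transitivity of the trace gives $T_{\cZ}(\eta)=\Tr_f\,T_0(\eta)$.

Let $b\in B$ be a general closed point. The map $\phi$ embeds the scheme
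theoretic fibre $\cZ'_b$ into $X-D$ and is \'etale along it. So if $I$ is the
ideal of the image, then $\cO_X/I^2=\cO_{\cZ'}/\mm_b^2\cO_{\cZ'}$. By Proposition
\ref{frob}(2), specialized to $b$, the forms $\phi^*\eta$ fill up
$\omega_{\cZ'}/\mm_b^2\omega_{\cZ'}$. The trace from $\omega_{\cZ'}$ to $\omega_B$
is surjective near $b$. Therefore the forms $\Tr_f\,T_0(\eta)$ fill up
$\omega_B/\mm_b^2\omega_B$. In particular we can choose $n+1$ of them whose ratios
are local coordinates at $b$. \hfill$\Box$

\section{Finiteness Theorem, the general case}

We now allow $H$ to be any subgroup of $\Sp(2g,\QQ)$ commensurable with $\Gamma$.

\begin{prop}\label{prime}
There is a good prime $p\leq C\log^22d$.
\end{prop}

{\em Proof.} The adelic closure $\widehat H$ lies in a product $G=\prod G_\ell$ of
maximal compact subgroups of the groups $\Sp(2g,\QQ_\ell)$. Give the
hyperspecial subgroups volume one. The other maximal compact subgroups then have
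volume at most $1/2$. By strong approximation and the congruence subgroup
property,
$$d=|G:\widehat H|\cdot\prod_\ell{\rm vol}(G_\ell)^{-1}.$$
So each of the following holds for at most $\log_2d$ primes: $G_\ell$ is not
hyperspecial; $\ell$ divides $|G:\widehat H|$; the projection
$\widehat H\to G_\ell$ is not onto.

For any other $\ell$, the group $\widehat H$ contains a Sylow pro-$\ell$ subgroup
of $G$. Then $\widehat H\cap G_\ell$ is normal in $G_\ell$ and contains a Sylow
pro-$\ell$ subgroup of $G_\ell$. These Sylow subgroups generate
$G_\ell\simeq\Sp(2g,\ZZ_\ell)$, so $\widehat H\supseteq G_\ell$. Hence one of the
first $3\log_2d+3$ primes is good. \hfill$\Box$

\begin{prop}\label{main}
{\bf Finiteness Theorem.} A subfield of index $\delta$ in $\CC({\cal H}/H)$ is of
general type if $\delta\leq d/p^C$ for some good prime $p$, or if
$\delta\leq d/(C\log^C2d)$. For fixed $\delta$, all subfields of index at most
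$\delta$ are of general type for all but finitely many $H\subseteq\Gamma$ of
finite index.
\end{prop}

{\em Proof.} Replace $H$ by its subgroup that acts trivially on $\Xi/3\Xi$ and
$\Xi^\vee/3\Xi^\vee$. This keeps $p$ good, does not decrease $d$, and multiplies
$\delta$ by at most $C$. Let $B$ be a smooth projective model of the subfield.
Under the identification made in Section 2, both $B$ and the rational map to $B$
are defined over a finite extension $E$ of the fraction field of $W(k)$.

The special fibre $\overline X$ defines a valuation of the function field of
$\overline{\cal X}_E$. Its restriction to $E(B)$ has a residue field
$K\subseteq k(X)$ of index at most $\delta$. If $\delta\leq d/p^C$, then
Proposition \ref{charp} applies to $K$, because $V\geq d/C$. By Proposition
\ref{lift} below, $B$ is of general type.

The second condition on $\delta$ implies the first by Proposition \ref{prime}.
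The last statement holds because $\Gamma$ is finitely generated, and so has only
finitely many subgroups of each index. \hfill$\Box$

\begin{rem}
{\rm The subgroup used in this proof is normal and has bounded index in $H$.
Take the norms of $n+1$ general sections of the base point free system from
Proposition \ref{L}, constructed now over $\CC$. They have bounded weight and no
common zeros on the Satake compactification of ${\cal H}/H$. So they define a
finite map to $\PP^n$ of degree at most $Cd$. This proves the optimality claimed
in the introduction. Together with Proposition \ref{main} it gives
$$d/(C\log^C2d)\ \leq\ {\rm irr}({\cal H}/H)\ \leq\ Cd$$
for the degree of irrationality, and ${\rm irr}({\cal H}/H)\geq d/p^C$ for every
good prime $p$.}
\end{rem}

\section{Varieties of general type and reduction modulo $p$}

This section does not depend on the previous ones. Canonical forms on a special
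fibre need not lift to characteristic zero. We show that their products lift
after a fixed twist. The induction is modelled on the proofs of invariance of
plurigenera by Siu \cite{Siu} and P\u aun \cite{Paun}. In place of analytic
extension it uses the stable sections of \cite{BMP}. As before,
$k=\overline{\FF}_p$.

\begin{dfn}
Let $K$ be a function field of dimension $n$ over $k$. Let $U\neq0$ be a finite
dimensional $k$-subspace of a one-dimensional $K$-vector space. Choose a
projective model $S$ of $K$ on which $U$ generates an invertible sheaf $M$, and
put
$$\St_K(U)=\bigcap_{S'\to S}\Tr\,H^0(S',\omega_{S'}\otimes M),$$
where $S'$ runs over the normal projective alterations of $S$.
\end{dfn}

Any two alterations are dominated by a third, and the images decrease under
domination. So this space does not depend on $S$, and it depends on $U$ only
through $M$. For the same reason
\begin{equation}\label{rules}
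U'\cdot\St_K(U)\subseteq\St_K(U'U),\qquad\Tr\,\St_{K'}(U)\subseteq\St_K(U),
\end{equation}
where $U'$ is another such subspace, $U'U$ is the span of the products, and $K'$
is a finite extension of $K$.

\begin{lem}\label{stable}
Let $\overline X$ be a smooth projective variety over $k$, and let
$K\subseteq k(\overline X)$ have finite index. There is a finite dimensional
$U\subset K$, whose ratios generate $K$, such that
$\Tr(\omega)\,U\subseteq\St_K(U)$ for every regular $n$-form $\omega$ on
$\overline X$.
\end{lem}

{\em Proof.} Write $K'=k(\overline X)$, and let $M$ be very ample on
$\overline X$. Suppose that $\xi\in H^n(\overline X,M^{-m})$ dies on an alteration
$S'$. For large $a$ there is a section of
$\omega_{S'}\otimes\omega_{\overline X}^{-1}\otimes M^a$ with nonzero trace
$s\in H^0(M^a)$. Multiplication by $s$ on cohomology factors through pullback to
$S'$, so $s\,\xi^q=0$ for all powers $q$ of $p$. Thus $\xi$ lies in the tight
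closure of zero in the top local cohomology of the section ring of $M$. This
ring is regular away from the vertex, so that tight closure has finite length,
by the existence of test elements \cite{HH}. Hence $\xi=0$ once $m$ is large,
independently of $S'$. By duality, $U_0=H^0(M^m)$ satisfies
$$\St_{K'}(U_0)=H^0(\omega_{\overline X}\otimes M^m)\supseteq\omega\,U_0.$$

By flattening, there is a projective model $X'\to\overline X$ of $K'$ that is
finite over a projective model $S$ of $K$. Let $N$ be sufficiently ample on $S$.
Put $U=H^0(S,N)$, viewed inside $K$, and $U'=H^0(X',N\otimes M^{-m})$. By Serre
vanishing $U'U_0=H^0(X',N)$, and this space generates the same sheaf as $U$. By
(\ref{rules}),
$$\omega\,U\subseteq\omega\,U_0U'\subseteq\St_{K'}(U_0U')=\St_{K'}(U).$$
It remains to take the trace. \hfill$\Box$

\medskip
Let $O$ be the ring of integers of a finite extension $E$ of the fraction field
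of $W(k)$. We use the following theorem of Bhatt \cite{Bhatt}; see also
\cite[Section 3]{BMP}. Let $\cY$ be an integral flat projective $O$-scheme of
dimension $n+1$, let $\cY^+$ be its absolute integral closure, and let $M$ be a
semiample and big line bundle on $\cY$. Then $H^n_{\mm}(\cY^+,M^{-1})=0$, where
the subscript denotes supports in the special fibre. The next lemma is a form of
the lifting theorem of \cite{BMP}.

\begin{lem}\label{bhatt}
Assume in addition that $\cY$ is normal, and let $S$ be a component of its
special fibre. Suppose that a section of $\omega_S\otimes M$ is a trace from every
finite normal cover of $S$. Then it is the residue of a global section of
$\omega_{\cY}(S)\otimes M$.
\end{lem}

{\em Proof.} The residue map is Matlis dual to the boundary map
$$H^n(S,M^{-1})\to H^{n+1}_{\mm}(\cY,I_S\otimes M^{-1}).$$
So we must show that the section annihilates every class $\xi$ in the kernel.
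Choose a closed embedding $S^+\subset\cY^+$ over $S\subset\cY$. The image of
$\xi$ in $H^n(S^+,M^{-1})$ also has zero boundary. It therefore comes from
$H^n_{\mm}(\cY^+,M^{-1})=0$. Hence $\xi$ dies on some finite normal cover of $S$,
and it pairs to zero with every trace from that cover. \hfill$\Box$

\begin{prop}\label{lift}
Let $\overline{\cal X}$ be smooth and projective over $O$, with connected fibres
of dimension $n$ and special fibre $\overline X$. Let $B$ be a smooth projective
$n$-fold over $E$ with $E(B)\subseteq E(\overline{\cal X})$. Let $v$ be the
valuation of $E(B)$ induced by $\overline X$, and let $K\subseteq k(\overline X)$
be its residue field. Suppose that there are regular $n$-forms
$\omega_0,\dots,\omega_n$ on $\overline X$ whose traces to $K$ have algebraically
independent ratios. Then $B$ is of general type.
\end{prop}

{\em Proof.} The field $K$ has finite index in $k(\overline X)$, so $v$ is
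divisorial. A uniformizer of $O$ is a uniformizer of $v$. Hence the valuation
ring is essentially smooth over $O$, and $v$-integral rational pluricanonical
forms on $B$ reduce to pluricanonical forms of $K$.

Take $U$ from Lemma \ref{stable}. Choose a divisor $N$ on $B$ such that
$H^0(B,N)$ contains lifts of a basis of $U$. Let $Q$ be the span of the forms
$\Tr\,\omega_i$, and put $U_m=Q^mU$. We claim that every element of $U_m$ is the
reduction of an element of $H^0(B,mK_B+N)$. This holds for $m=0$.

Assume it for $m$, and lift a basis of $U_m$. Choose a normal flat projective
$O$-model $\cY$ of $E(B)$ whose generic fibre maps to $B$, and on which these
lifts generate an invertible sheaf $M$. The ratios of elements of $U_m$ generate
$K$. Therefore $M$ is big as well as globally generated, and the centre of $v$ on
$\cY$ is a divisor $S$. The sheaf $M|_S$ is generated by $U_m$. By Lemma
\ref{stable} and (\ref{rules}),
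$$U_{m+1}=Q^m\cdot QU\subseteq Q^m\cdot\St_K(U)\subseteq\St_K(U_m).$$
By Lemma \ref{bhatt}, every element of $U_{m+1}$ is the residue of a section of
$\omega_{\cY}(S)\otimes M$. Up to sign, it is thus the reduction of that section
multiplied by a uniformizer. The map $\cY_E\to B$ is an isomorphism over the
points of codimension one, and over these points $M\subseteq\cO(mK_B+N)$. So the
section belongs to $H^0(B,(m+1)K_B+N)$, which proves the claim.

Forms with linearly independent reductions are linearly independent. Hence
$$\dim H^0(B,mK_B+N)\ \geq\ \dim U_m\ \geq\ \binom{m+n}{n}.$$
Omitting $N$ changes the left side by $O(m^{n-1})$, so $K_B$ is big.
\hfill$\Box$

\end{document}
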